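\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Thermalization for KdV]{Non-decaying solutions of KdV: thermalization\\ and the uniqueness of equilibria}
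\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time statistics of the Korteweg--de Vries equation in the thermodynamic limit. Take any almost periodic function, or a typical sample of any ergodic process of finite variance, and evolve a generic periodic approximation to it. We prove that the law of the solution converges as first the time and then the period tend to infinity. The limit depends on the data only through the density of states of its Lax operator. This generalized Gibbs ensemble is the limit of Haar measure along every sequence of isospectral tori with that limiting density of states and bounded mean square, and we describe it explicitly. On the line, we show that every ergodic law on uniformly bounded potentials that is preserved by the commuting flows is one of these ensembles. Consequently, an almost periodic function can have a precompact orbit under all these flows only if it is reflectionless.
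\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behaviour of real-valued solutions of the Korteweg--de Vries equation
\begin{equation}\label{kdv}\tag{KdV}
\tfrac{d}{dt}q=-q'''+6qq'
\end{equation}
that do not decay at spatial infinity.

For periodic data the answer is classical \cite{MT}. The solution winds linearly around a torus, which consists of the periodic potentials with the same spectrum for $L=-\partial_x^2+q$. Deift \cite{Deift} conjectured that almost periodic data should also evolve almost periodically in time. This is known for certain reflectionless potentials \cite{BDGL,Egorova,EVY}, for which there is again a compact isospectral torus. Global solutions exist for all sufficiently smooth almost periodic data \cite{Kotani21}. However, Chapouto, Killip, and Vi\c{s}an \cite{CKV} showed that spatial almost periodicity can be lost by bounded solutions, which they also proved to be unique. For the defocusing cubic Schr\"odinger equation, Zhang \cite{Zhang} has shown that almost periodicity in time can fail even for smooth data. One is left to ask what should replace the torus in general.

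Physicists have proposed an answer. An extended integrable system is expected to forget everything about its initial data except the densities of its conserved quantities, and to relax to a \emph{generalized Gibbs ensemble} determined by them \cite{RDYO,Spohn}. For \eqref{kdv} the conserved densities are encoded in the density of states of $L$. This prediction underlies the theories of integrable turbulence and of soliton gases \cite{BDE,Zakharov}.

The rigorous results that we know of address different questions. Particular invariant measures on the line were constructed in \cite{FKV,KMV}, and the white noise flow was recently shown to be mixing \cite{Mix}. There the solution starts in equilibrium. Thermodynamic limits of finite-gap spectra were studied in \cite{El,EKMV,Venakides}, for specially scaled bands, and lead to the kinetic equation for solitons. For the hydrodynamic limit of the Toda lattice, see \cite{AN}. We know of no earlier theorem showing that the solutions of \eqref{kdv} from general non-decaying data have a limiting law. Our first objective is to prove such a theorem.

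By a \emph{state} we mean a translation-invariant Borel probability measure on $H^{-1}_\loc(\R)$ that is carried by real-valued $q\in L^2_\loc$ and satisfies
\[
\jb{q^2}:=\E\int_0^1q^2\,dx<\infty .
\]
Convergence of states means weak convergence. Write $\tau_xq=q(\cdot+x)$. We call a real $q_0\in L^2_\loc$ \emph{homogeneous} if
\[
\limsup_{\ell\to\infty}\frac1\ell\int_0^\ell q_0^2\,dx<\infty
\qtq{and}
\frac1\ell\int_0^\ell\delta_{\tau_xq_0}\,dx\ \text{ converges as $\ell\to\infty$}.
\]
Every almost periodic function is homogeneous, in the sense of either Bohr or Stepanov ($S^2$). So is almost every sample of a state. The limit above is a state, and we assign to $q_0$ its Lyapunov exponent $\gamma$ and its density of states $N$; see Section~\ref{S:green}.

Periodic data in $H^1$ will be called \emph{non-resonant} if their KdV frequencies are rationally independent. We will see that such data have full measure for every Gaussian measure of full support.

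\begin{theorem}\label{T:therm}
Let $q_0$ be homogeneous, with density of states $N$. There is a state $\nu_N$, depending only on $N$, with the following property. For each integer $\ell\geq1$, let $q^\ell(t)$ solve \eqref{kdv} with initial data in $H^1(\R/\ell\Z)$, and suppose that
\begin{equation}\label{approx}
\frac1\ell\int_0^\ell|q^\ell(0,x)-q_0(x)|^2\,dx\to0\quad\text{as }\ell\to\infty.
\end{equation}
Let $F$ be bounded and continuous on $H^{-1}_\loc(\R)$.

{\rm(i)} If each $q^\ell(0)$ is non-resonant, then
\[
\lim_{\ell\to\infty}\ \lim_{T\to\infty}\ \frac1T\int_0^TF\bigl(q^\ell(t)\bigr)\,dt=\int F\,d\nu_N .
\]

{\rm(ii)} If each $q^\ell(0)$ is a Gaussian random element of $H^1(\R/\ell\Z)$ with full support and arbitrary mean, and \eqref{approx} holds in probability, then
\[
\lim_{\ell\to\infty}\ \lim_{t\to\infty}\ \E\,F\bigl(q^\ell(t)\bigr)=\int F\,d\nu_N .
\]
\end{theorem}

Part (ii) applies to any $H^1$ periodization of $q_0$ perturbed by arbitrarily weak noise, and it involves no averaging in time. No smallness, Diophantine, or spectral hypothesis is imposed on $q_0$, and $L$ need not be bounded below.

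Theorem~\ref{T:therm} rests on a statement about isospectral tori, which also identifies $\nu_N$. Let $g_\la(x)$ be the diagonal of the kernel of $(L-\la)^{-1}$. Let $\alpha_\pm$ be the spectral measures of $L$ on the two half-lines $\pm x>0$ with a Dirichlet condition at the origin. When $x$ is omitted, it is understood to be $0$.

\begin{theorem}\label{T:limit}
Let $\nu_n$ be the Haar measures on a sequence of finite-gap or periodic isospectral tori. Suppose that $\sup_n\jb{q^2}_{\nu_n}<\infty$ and that their densities of states converge vaguely to $N$. Then $\nu_n$ converges to a state $\nu_N$ that depends only on $N$. Writing $K(b,\la)=\E[g_b/g_\la]$ for $b,\la\in\C\setminus\R$, this state is determined by the following properties.

{\rm(a)} For non-real $b_1,\dots,b_k$ and $\la_1,\dots,\la_k$ with $b_i\ne\la_j$,
\begin{equation}\label{giambelli}
\E\Bigl[\prod_{i=1}^k\frac{g_{b_i}}{g_{\la_i}}\Bigr]\det\Bigl[\frac1{b_i-\la_j}\Bigr]=\det\Bigl[\frac{K(b_i,\la_j)}{b_i-\la_j}\Bigr].
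\end{equation}

{\rm(b)} For $b\in\C_+$ and $c\in\C$, the function
\begin{equation}\label{u def}
u(\la)=\Re\Bigl[c\,\frac{K(b,\la)}{b-\la}+\bar c\,\frac{K(\bar b,\la)}{\bar b-\la}\Bigr]
\end{equation}
is bounded away from its poles $b,\bar b$, and $|u-a\gamma|$ is subharmonic on $\C\setminus\{b,\bar b\}$ for every $a\in\R$. Here $\gamma$ is the Lyapunov exponent associated to $N$.

{\rm(c)} Conditionally on $\alpha=\alpha_++\alpha_-$, the continuous part of $\alpha$ is shared equally between $\alpha_+$ and $\alpha_-$. Each atom is given whole to one of them, by independent tosses of a fair coin.
\end{theorem}

Property (b) determines $K$, property (a) then determines the law of $\alpha$, and (c) recovers the law of $q$. The fine structure of the bands and gaps plays no role.

Our second objective is to characterize these ensembles directly on the line. We do this for bounded potentials, the setting of \cite{CKV}. Following \cite{KMV,KV}, we represent the KdV hierarchy by the commuting flows
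\begin{equation}\label{flows}
\tfrac{d}{dt}q=\Re\bigl(c\,g_b'\bigr),\qquad b\in\C\setminus\R,\quad c\in\C.
\end{equation}
These are ordinary differential equations in $L^\infty(\R)$. The usual polynomial flows are the coefficients in the expansion of $g_b'$ as $b\to\infty$.

\begin{definition}
A \emph{bounded equilibrium} is a state that is carried by a ball in $L^\infty(\R)$ and preserved by all the flows \eqref{flows}. It is \emph{ergodic} if every measurable function that is invariant under translations and under these flows is almost surely constant.
\end{definition}

\begin{theorem}\label{T:unique}
An ergodic bounded equilibrium with density of states $N$ is equal to $\nu_N$. In particular, there is at most one for each $N$.
\end{theorem}

The introduction of \cite{CKV} explains why Deift's conjecture was plausible: one expects all the commuting flows to be conjugate to translations on a compact group. Theorem~\ref{T:unique} shows that this picture cannot extend beyond the reflectionless potentials.

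\begin{corollary}\label{C:deift}
Let $q_0$ be Bohr almost periodic. Suppose that its orbit under the group generated by translations and the flows \eqref{flows} is defined and is precompact in $L^\infty(\R)$. Then the Lyapunov exponent of $q_0$ vanishes at almost every point of the spectrum. Hence, by Kotani theory \cite{Kotani84}, $q_0$ is reflectionless.
\end{corollary}

Let us be clear about what is not proved. The order of the limits in Theorem~\ref{T:therm} matters to our argument, and we do not treat the limit $t\to\infty$ for \eqref{kdv} posed directly on the line. We do not show that every $\nu_N$ is ergodic. Theorem~\ref{T:unique} and Corollary~\ref{C:deift} use all the commuting flows, not \eqref{kdv} alone.

The proofs combine three observations. First, the fluxes of the conservation laws form a Cauchy matrix, and determinants of gradients are weakly continuous. This gives (a). The $2\times2$ case is Tartar's commutation relation \cite{Tartar}, known in physics as Zamolodchikov's factorization \cite{Zam}. Determinantal formulas for averages over a finite-gap torus are familiar from the work of Smirnov \cite{Smirnov}, and identities of the form \eqref{giambelli} are called Giambelli compatibility in \cite{BOS}.

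Second, $|u-a\gamma|$ is, up to normalization, the Lyapunov exponent of the Lax pair along a spacetime ray. It is therefore subharmonic, as in \cite{CS}. We show in Section~\ref{S:unique} that this forces $\Delta u=(u/\gamma)\Delta\gamma$ and so determines $u$. This equation is a weak form of the equation for the effective velocity of a soliton gas \cite{El}. The coefficient $\Delta\gamma/\gamma$ plays the role of the `strange term' of Cioranescu and Murat \cite{CM}.

Third, the remaining moments of an equilibrium satisfy a Fuchsian system in the spectral parameter, so that Liouville's theorem determines them. This is the content of Section~\ref{S:equil}.

\section{The Green's function}\label{S:green}

Let $\cQ$ be the set of real $q$ with $\|q\|_*^2:=\int q^2(1+x^2)^{-1}dx<\infty$. For any state, $\E\|q\|_*^2=\pi\jb{q^2}$, so states are carried by $\cQ$. The balls of $\cQ$ are compact in $H^{-1}_\loc$, and on them convergence coincides with weak convergence in $L^2_\loc$.

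\begin{lemma}\label{L:compact}
The states with $\jb{q^2}\leq\Lambda$ form a compact set. Suppose $\nu_n\to\nu$ in this set, and let $F$ be continuous on each ball of $\cQ$ with $|F(q)|\lesssim1+\|q\|_{L^2(0,1)}$. Then $\int F\,d\nu_n\to\int F\,d\nu$.
\end{lemma}

\begin{proof}
Each such state gives mass at most $\pi\Lambda r^{-2}$ to $\{\|q\|_*>r\}$, and $\jb{q^2}$ is lower semicontinuous. This gives compactness. By uniform integrability we may assume that $F$ is bounded. Extend its restriction to $\{\|q\|_*\leq r\}$ to a continuous function with the same bound, pass to the limit in $n$, and then send $r\to\infty$.
\end{proof}

If $q\in\cQ$, then $\int_n^{n+1}|q|\lesssim\jb n$. Hence solutions of $L\psi=0$ obey $\|\psi'\|_{L^2(n,n+1)}\lesssim\jb n\|\psi\|_{L^2(n-1,n+2)}$. As $\sum\jb n^{-1}=\infty$, the constancy of the Wronskian shows that $L$ is limit point at $\pm\infty$. For $\la\notin\R$, let $\psi_\pm$ be the solutions of $L\psi=\la\psi$ that are square integrable near $\pm\infty$. We set
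\[
m_\pm=\pm\frac{\psi_\pm'}{\psi_\pm},\qquad g=\frac{-1}{m_++m_-},\qquad \rho=\frac1{2g},\qquad p=m_+-m_-=\frac{g'}g,
\]
and $\kappa=\sqrt{-\la}$ with $\Re\kappa>0$. The two functions $M^\pm=\pm m_\pm=\frac12p\mp\rho$ solve the Riccati equation
\begin{equation}\label{riccati}
M'=q-\la-M^2.
\end{equation}

We use the following standard facts; see, for example, \cite{GS}.
\begin{itemize}
\item[(W1)] As functions of $\la$, the functions $m_\pm$ and $g$ map $\C_+$ to itself and commute with complex conjugation. The measures $\alpha_\pm$ and $\alpha=\alpha_++\alpha_-$ are those in the Herglotz representations of $m_\pm(0;\cdot)$ and $-1/g(0;\cdot)$.
\item[(W2)] On each ball of $\cQ$, the $m_\pm$ depend continuously on $q$, locally uniformly in $(x,\la)$. (The Weyl discs on a finite interval depend continuously on $q$, and they shrink to a point.) Thus $\alpha_\pm$ are vaguely continuous on each ball.
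\item[(W3)] As $\la=iy\to i\infty$, we have $m_\pm(x;\la)=-\kappa+o(1)$ for every $x$. At Lebesgue points of $q$, we have $m_\pm(x;\la)=-\kappa-\frac{q(x)}{2\kappa}+o(|\kappa|^{-1})$.
\item[(W4)] The measure $\alpha_\pm$ determines $q$ on the half-line $\pm x>0$.
\end{itemize}
By (W4), a state is determined by the law of $(\alpha_+,\alpha_-)$. By (W1) and the Schwarz--Pick lemma, $|\partial_\la\log g|\leq|\Im\la|^{-1}$. Therefore
\begin{equation}\label{harnack}
|g_b/g_\la|\leq C(b,\la)\qtq{and}|g_i/g_{iy}|\leq y\quad\text{for }y\geq1,
\end{equation}
where $C$ is locally bounded on $(\C\setminus\R)^2$ and is \emph{independent of $q$}. Thus $K$ is defined for every state and is holomorphic in each variable. By (W3) and dominated convergence,
\begin{equation}\label{K decay}
K(b,iy)=o(y)\quad\text{as }y\to\infty.
\end{equation}

The logarithmic derivative of $\psi_+'-\kappa\psi_+$ is $q/(m_+-\kappa)-\kappa$, and $|m_+-\kappa|\geq|\Im\kappa|$. The Lyapunov exponent of a state is therefore
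\begin{equation}\label{gamma}
\gamma(\la)=\Re\Bigl[\kappa-\E\int_0^1\frac{q\,dx}{m_+-\kappa}\Bigr],\qtq{and}|\gamma(\la)-\Re\kappa|\leq\frac{\jb{q^2}^{1/2}}{|\Im\kappa|}.
\end{equation}
This function is harmonic off $\R$. It is also \emph{even}, by which we mean $\gamma(\bar\la)=\gamma(\la)$. It depends continuously on the state in the setting of Lemma~\ref{L:compact}. For states carried by a ball in $L^\infty$, it equals $\Re\E\rho_\la$.

For bounded ergodic potentials it is classical that $\gamma$ is non-negative, increasing in $|\Im\la|$, and subharmonic on $\C$. Moreover, $\Delta\gamma=2\pi N$, where $N$ is the density of states measure; see \cite{CL,JM}. We take this Thouless formula as the definition of $N$ for the other states that we meet. Throughout, subharmonic means that the distributional Laplacian is non-negative.

\section{Commuting flows}\label{S:flows}

On a ball of $L^\infty(\R)$, and for fixed $\la\in\C_+$, the values of $m_\pm$ lie in a compact subset of $\C_+$. The maps $q\mapsto m_\pm$ are smooth from $L^\infty$ to $L^\infty$, with derivatives bounded on balls. In particular, \eqref{flows} is locally well-posed, with an existence time that is uniform on balls. We write $X_b$ for the derivative in the complex direction $g_b'$, so that \eqref{flows} is the flow of $Y=\frac12(cX_b+\bar cX_{\bar b})$. The next lemma is a version of identities from \cite{KMV,KV}.

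\begin{lemma}\label{L:ident}
Let $M$ denote either of $M^\pm(\la)$. Then
\begin{align}
X_bM&=\frac{g_b}2\Bigl[1-\frac{(M-\frac12p_b)^2-\rho_b^2}{b-\la}\Bigr],\label{XM}\\
X_b\log g_\la&=\frac{g_b\,(p_\la-p_b)}{2(b-\la)},\qquad
X_bp_\la=g_b\Bigl[1-\frac{\frac14(p_\la-p_b)^2+\rho_\la^2-\rho_b^2}{b-\la}\Bigr].\label{Xg}
\end{align}
The flows \eqref{flows} commute with each other and with translations. The functions
\[
j_{b,\la}=\frac{g_b}{4(b-\la)g_\la}\qtq{satisfy}X_b\rho_\la=j_{b,\la}'\qtq{and}X_{b_1}j_{b_2,\la}=X_{b_2}j_{b_1,\la}.
\]
\end{lemma}

\begin{proof}
Let $\Pi=g_b\,(M-M^+(b))(M-M^-(b))$. By \eqref{riccati} and $g_b'=p_bg_b$,
\[
\Pi'=-2M\Pi+(b-\la)(2Mg_b-g_b').
\]
Hence the right-hand side $V$ of \eqref{XM} solves $V'=g_b'-2MV$, which is the linearization of \eqref{riccati}. Both $V$ and $X_bM$ are bounded. The homogeneous solution $\psi_\pm^{-2}$ is not, so \eqref{XM} follows.

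Taking the difference and the sum of the two cases gives \eqref{Xg} and the formula for $X_b\rho_\la$. Next, $X_bg_\la=(g_bg_\la'-g_b'g_\la)/(2(b-\la))$ is symmetric in $b$ and $\la$, so the vector fields commute. Finally, \eqref{Xg} gives
\[
X_{b_1}j_{b_2,\la}=-\tfrac14\,g_{b_1}g_{b_2}\,\rho_\la\;p[b_1,b_2,\la],
\]
where the last factor is the second divided difference of $p$. This is symmetric in $b_1$ and $b_2$.
\end{proof}

\begin{proposition}\label{P:equil}
Let $\nu$ be an ergodic bounded equilibrium. For each $\la\notin\R$, the spatial mean of $\rho_\la$ is almost surely constant. Moreover, $\nu$ has properties {\rm(a)} and {\rm(b)} of Theorem~\ref{T:limit}.
\end{proposition}

\begin{proof}
Fix $\la\notin\R$. For $Y=\frac12(cX_b+\bar cX_{\bar b})$ put $j_Y=\frac12(cj_{b,\la}+\bar cj_{\bar b,\la})$, and for $Y=\partial_x$ put $j_Y=\rho_\la$. Take finitely many such fields $Y_1,\dots,Y_n$ and let $\Phi_s$, $s\in\R^n$, be their joint flow, which is almost surely global. By Lemma~\ref{L:ident} there is a Lipschitz function $H_\la(s)$ with $H_\la(0)=0$ and $\partial_{s_i}H_\la=j_{Y_i}(\Phi_sq)$. We claim that almost surely,
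\begin{equation}\label{heights}
T^{-1}H_\la(Ts)\to\sum_is_i\,\E j_{Y_i}\quad\text{locally uniformly in $s$ as $T\to\infty$.}
\end{equation}

For fixed $s$ the limit exists by Birkhoff's theorem. Replacing $q$ by its image under any one of our flows changes $H_\la(Ts)$ by $O(1)$, as we see by adding that flow to the list. (If its parameter $b$ equals $\la$ or $\bar\la$, first subtract the constant $1/(4(b-\la))$ from $j_{b,\la}$, which removes the pole.) By ergodicity, the limit equals its mean. The convergence is locally uniform because the functions are uniformly Lipschitz. This proves \eqref{heights}, and the case $Y_1=\partial_x$ is the first assertion.

For (a) we may assume, by continuity, that $\bar b_i\neq\la_j$. Use the $2k$ flows with $b=b_i$ and $c\in\{1,\sqrt{-1}\}$. When uniformly Lipschitz maps converge locally uniformly, the minors of their Jacobian matrices converge weak-$*$; see \cite[\S8.2.4]{Evans}. Apply this to $T^{-1}(H_{\la_1},\dots,H_{\la_k})(Ts)$, integrate over the unit cube, and take expectations. Each $X_{b_i}$ is a complex linear combination of our flows, so we obtain
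\[
\E\det[j_{b_i,\la_j}]=\det[\E j_{b_i,\la_j}].
\]
Factoring $g_{b_i}$ out of the rows and $1/g_{\la_j}$ out of the columns on the left gives \eqref{giambelli}.

We turn to (b). Equation \eqref{XM} is the Riccati equation for the ratio $M=\Psi_2/\Psi_1$ under the traceless linear system
\[
\dot\Psi=\mathsf V_b\Psi,\qquad
\mathsf V_b=\begin{pmatrix}-\frac12\beta p_b&\beta\\[2pt] \frac12g_b-\beta(\frac14p_b^2-\rho_b^2)&\frac12\beta p_b\end{pmatrix},\qquad\beta=\frac{g_b}{2(b-\la)}.
\]
Fix $a\in\R$. Let $\mathsf A(q;\la)$ be the propagator of $\frac12(c\mathsf V_b+\bar c\mathsf V_{\bar b})$ along the flow of $Y$ for unit time, followed by the transfer matrix of $L-\la$ over a distance $-a$. This defines an $SL(2,\C)$ cocycle over the measure-preserving map $\tau_{-a}e^Y$. It is holomorphic in $\la\in\C\setminus\{b,\bar b\}$, \emph{including real $\la$}, and is locally bounded uniformly in $q$. Its Lyapunov exponent $\lim n^{-1}\E\log\|\mathsf A_n\|$ is a decreasing limit along $n=2^k$ of subharmonic functions, and so is subharmonic there.

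For $\la\notin\R$, the cocycle is diagonal in the frame $(1,M^+)$, $(1,M^-)$, which is bounded and has bounded inverse. The product of the two diagonal entries is thus bounded above and below. The logarithm of their ratio changes at rate $\beta(M^--M^+)=2j_{b,\la}$ along $X_b$, and at rate $2\rho_\la$ along $x$. Hence $\log\|\mathsf A_n\|=|\Re H_\la(n,-an)|+O(1)$, where $H_\la$ is built from $Y$ and $\partial_x$. By \eqref{heights}, the Lyapunov exponent equals
\[
|\Re\E j_Y-a\Re\E\rho_\la|=|\tfrac18u-a\gamma|.
\]
This proves subharmonicity. Taking $a=0$ also shows that $u$ is bounded outside any neighbourhood of $\{b,\bar b\}$, because the matrices $\mathsf V_b$ and $\mathsf V_{\bar b}$ are bounded there.
\end{proof}

\section{Uniqueness}\label{S:unique}

In this section, $\gamma\geq0$ is any function that is even, locally bounded, and subharmonic on $\C$, harmonic off $\R$, and unbounded. Then $\gamma>0$ off $\R$. Fix $b\in\C_+$, and let $D$ be the union of the closed discs of radius $\frac12\Im b$ about $b$ and $\bar b$.

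\begin{definition}
A real-valued function $u$ is \emph{compatible} with $\gamma$ if it is even, harmonic on $\C\setminus(\R\cup\{b,\bar b\})$, and bounded on $\C\setminus D$, and $|u-a\gamma|$ is subharmonic on $\C\setminus\{b,\bar b\}$ for every $a\in\R$.
\end{definition}

The function \eqref{u def} is always even and harmonic off $\R\cup\{b,\bar b\}$, so property (b) says exactly that it is compatible with $\gamma$. The maximum principle for bounded subharmonic functions in the plane shows that a compatible function obeys
\begin{equation}\label{max}
|u|\leq\max_{\partial D}|u|\quad\text{on }\C\setminus D.
\end{equation}

\begin{proposition}\label{P:liouville}
If $u$ and $\tilde u$ are compatible with $\gamma$, and $u-\tilde u$ is harmonic near $b$ and $\bar b$, then $u=\tilde u$.
\end{proposition}

\begin{proof}
Non-negative, locally bounded, subharmonic functions belong to $H^1_\loc$, by Caccioppoli's inequality. This applies to $\gamma$, and to $|u|$ away from $b,\bar b$. As $u$ is even and is smooth off $\R$, it too belongs to $H^1_\loc$ away from $b,\bar b$.

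Let $f=u-a\gamma$. Suppose that $\phi\in H^1$ is non-negative, has compact support avoiding $b$ and $\bar b$, and vanishes where $f\leq0$. Then $\nabla\phi=0$ almost everywhere on $\{f\leq0\}$, and so
\begin{equation}\label{test}
\int\nabla\phi\cdot\nabla f=\int\nabla\phi\cdot\nabla|f|\leq0.
\end{equation}
We will use the logarithmic cutoffs $\chi_r$, which equal $1$ for $|\la|\leq r$, vanish for $|\la|\geq r^2$, and satisfy $\int|\nabla\chi_r|^2\to0$ as $r\to\infty$.

\smallskip\noindent\textbf{Step 1: $|u|\lesssim\gamma$ on $\C\setminus D$.}
Choose $a>0$ so that $f\leq0$ on $\partial D$. In \eqref{test}, take $\phi=\chi_r^2f_+$ outside $D$ and $\phi=0$ in $D$. This gives
\[
\int_{\C\setminus D}\chi_r^2|\nabla f_+|^2\leq4\int_{\C\setminus D}f_+^2|\nabla\chi_r|^2 .
\]
The right-hand side tends to zero because $f_+\leq|u|$ is bounded. Thus $f_+$ is constant outside $D$, hence zero. The same argument applies to $-u$.

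\smallskip\noindent\textbf{Step 2: $\operatorname{div}(\gamma\nabla u-u\nabla\gamma)=0$ on $\C\setminus D$.}
Let $\chi\geq0$ be a test function supported in $\C\setminus D$, and let $\delta>0$. For $n\in\Z$ put
\[
\phi_n=\chi\cdot\bigl(\gamma-|\delta^{-1}u-n\gamma|\bigr)_+ .
\]
By Step 1, only finitely many of these are non-zero. They are $\chi\gamma$ times the usual hat functions of $u/(\delta\gamma)$, so $\sum\phi_n=\chi\gamma$ and $\sum n\delta\,\phi_n=\chi u$. Also, $\phi_n$ vanishes where $u\leq(n-1)\delta\gamma$. Summing \eqref{test} with $a=(n-1)\delta$, we find
\[
\int\nabla(\chi\gamma)\cdot\nabla u-\int\nabla\bigl(\chi(u-\delta\gamma)\bigr)\cdot\nabla\gamma\leq0 .
\]
Sending $\delta\to0$ yields $\int\nabla\chi\cdot(\gamma\nabla u-u\nabla\gamma)\leq0$. Replacing $u$ by $-u$ gives equality.

\smallskip\noindent\textbf{Step 3: Conclusion.}
The difference $d=u-\tilde u$ is harmonic off $\R$ and bounded on $\C$, lies in $H^1_\loc(\C)$, and obeys $|d|\lesssim\gamma$. The field $W=\gamma\nabla d-d\nabla\gamma$ is divergence-free on all of $\C$, by Step 2 and by harmonicity off $\R$. Testing it against $\chi_r^2d/(\gamma+\eps)$ gives
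\[
\int\chi_r^2\,\frac{|W|^2+\eps W\cdot\nabla d}{(\gamma+\eps)^2}=-2\int\chi_r\,d\;\frac{W\cdot\nabla\chi_r}{\gamma+\eps}.
\]
Since $|W|\lesssim\gamma(|\nabla d|+|\nabla\gamma|)$, we may send $\eps\to0$ by dominated convergence. By Cauchy--Schwarz,
\[
\int\chi_r^2\,|W/\gamma|^2\leq4\int d^2|\nabla\chi_r|^2\to0\quad\text{as }r\to\infty.
\]
Thus $W=0$, so $d/\gamma$ is constant on each half-plane. As $d$ is bounded and $\gamma$ is not, $d=0$.
\end{proof}

\begin{corollary}\label{C:law}
Suppose that two states have the same Lyapunov exponent $\gamma$, which is as above, and that both have properties {\rm(a)} and {\rm(b)}. Then they give the same law to the function $\la\mapsto g_\la(0)$, and hence to $\alpha$.
\end{corollary}

\begin{proof}
As $K(b,b)=1$, the singular part of \eqref{u def} does not depend on the state. By Proposition~\ref{P:liouville}, the two states have the same $u$ for every $b$ and $c$. The holomorphic function of $\la\in\C_+$ in square brackets in \eqref{u def} is determined by its real part, in view of \eqref{K decay}. Varying $c$ and using conjugation symmetry, we see that the two states have the same $K$.

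By \eqref{giambelli}, and by continuity when points coincide, they also give the same expectation to every product of ratios $g_b/g_\la$. These ratios are bounded and the family is closed under conjugation, so they have the same joint law. Finally, (W3) gives $g_b=\lim_{y\to\infty}(2\kappa)^{-1}g_b/g_{iy}$, where $\kappa=\sqrt{-iy}$.
\end{proof}

\section{The thermodynamic limit}\label{S:limit}

We begin by recalling the classical description of isospectral tori. Let $\Sigma$ be a half-line with $n$ bounded open gaps removed. The reflectionless potentials with spectrum $\Sigma$ are smooth and bounded, and they form an $n$-dimensional torus. It is parametrized by the Dirichlet data $(\mu_j,\sigma_j)$, where $\mu_j$ lies in the closure of the $j$th gap and $\sigma_j=\pm$. The following can be found in \cite[Chapter 1]{GH}.
\begin{itemize}
\item[(T1)] The Abel map linearizes translations and the KdV hierarchy, whose flows span the tangent space of the torus. On the torus, the fields $g_b'$ are linear combinations of these flows and have the same span. Thus Haar measure is an ergodic bounded equilibrium.
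\item[(T2)] The measure $\alpha$ depends only on the $\mu_j$, and
\[
\alpha_\pm=\tfrac12\alpha_{\mathrm{ac}}+\sum_{j:\,\sigma_j=\pm}\alpha(\{\mu_j\})\,\delta_{\mu_j}.
\]
For each choice of signs, the Jacobian of the Abel map is the same multiple of $\prod_{i<j}|\mu_i-\mu_j|\prod_j|R(\mu_j)|^{-1/2}$, where $R$ is the monic polynomial whose roots are the band edges. Thus, under Haar measure, the $\sigma_j$ are independent fair signs that are independent of the $\mu_j$.
\end{itemize}

For periodic potentials we use the Birkhoff coordinates of Kappeler and P\"oschel \cite[Chapters 1, 3, and 4]{KP}.
\begin{itemize}
\item[(T3)] There is a real-analytic diffeomorphism $q\mapsto(\bar q,\zeta)$ from $L^2(\R/\ell\Z)$ onto $\R\times\{\zeta:\sum_{n\geq1}n|\zeta_n|^2<\infty\}$, where $\bar q$ is the mean of $q$. The isospectral tori are the sets on which $\bar q$ and all $|\zeta_n|$ are fixed. On each of them, $\int_0^\ell q^2$ and $\gamma$ are constant. If only finitely many $\zeta_n$ are non-zero, this is a finite-gap torus and the arguments of those $\zeta_n$ are Abel coordinates.
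\item[(T4)] For $H^1$ data, \eqref{kdv} preserves $\bar q$ and reads $\zeta_n(t)=e^{i\omega_nt}\zeta_n(0)$. The frequencies $\omega_n$ are real-analytic on $H^1(\R/\ell\Z)$ and constant on each torus. The matrix $\partial\omega_n/\partial|\zeta_m|^2$ at $q=0$ is diagonal with non-zero entries.
\end{itemize}

Let $\cE_\Lambda$ be the closure of the set of finite-gap Haar measures with $\jb{q^2}\leq\Lambda$, and let $\cE=\bigcup_\Lambda\cE_\Lambda$. Truncating $\zeta$ in (T3) shows that Haar measure on a periodic torus lies in $\cE_\Lambda$ whenever $\Lambda>\jb{q^2}$.

\begin{lemma}\label{L:gamma}
For a state in $\cE_\Lambda$, the Lyapunov exponent satisfies the standing hypotheses of Section~\ref{S:unique}, and
\begin{equation}\label{gamma bound}
0\leq\gamma(\la)\lesssim_\Lambda\jb\la^{1/2}.
\end{equation}
The density of states depends continuously on the state in $\cE_\Lambda$. Two states in $\cE$ with the same density of states have the same Lyapunov exponent.
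\end{lemma}

\begin{proof}
For a finite-gap torus, monotonicity in $|\Im\la|$ bounds $\gamma(\la)$ by its value at $\Re\la+i(1+|\la|)$. So \eqref{gamma bound} follows from \eqref{gamma}. Consequently, convergence of states in $\cE_\Lambda$ implies convergence of $\gamma$ in $L^1_\loc(\C)$. This preserves \eqref{gamma bound} and subharmonicity, and it gives the continuity of $N$.

By \eqref{gamma}, $\gamma(iy)=\Re\kappa+o(1)$, so $\gamma$ is unbounded. If two states have the same $N$, then the difference of their exponents is harmonic on $\C$ and is $O(\jb\la^{1/2})$. It is therefore constant, and the asymptotics at $i\infty$ show that it is zero.
\end{proof}

\begin{proposition}\label{P:abc}
Every $\nu\in\cE$ has properties {\rm(a)}, {\rm(b)}, and {\rm(c)} of Theorem~\ref{T:limit}.
\end{proposition}

\begin{proof}
Let $\nu_n\to\nu$ be finite-gap Haar measures in some $\cE_\Lambda$. By (T1) and Proposition~\ref{P:equil}, they satisfy (a) and (b). By \eqref{harnack} and Lemma~\ref{L:compact}, property (a) passes to the limit and $K_n\to K$.

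The functions $u_n$ are uniformly bounded on $\partial D$ by \eqref{harnack}, and hence on $\C\setminus D$ by \eqref{max}. Thus $u$ is bounded there, and $|u_n-a\gamma_n|\to|u-a\gamma|$ in $L^1_\loc(\C\setminus\{b,\bar b\})$. This proves (b).

We turn to (c). For $I\subset\R$, let $S_I$ be the map on pairs $(\alpha_+,\alpha_-)$ that exchanges their restrictions to $I$. By (T2), it preserves the law of this pair under $\nu_n$. These laws converge to the law under $\nu$, by (W2) and Lemma~\ref{L:compact}. Call $E\in\R$ good if it is $\nu$-almost surely not an atom of $\alpha$. All but countably many points are good. If $I$ is a finite union of intervals with good endpoints, then $S_I$ is almost surely continuous, and so it preserves the law under $\nu$.

Fix a real $f\in C_c(\R)$. Cover its support by finitely many disjoint intervals $I_1,I_2,\dots$ with good endpoints, and let $I$ be the union of a uniformly random subfamily. The map $S_I$ fixes $\alpha$ and changes the sign of $\beta=\alpha_+-\alpha_-$ on $I$. Hence, for every bounded measurable $\Phi$,
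\[
\E\bigl[\Phi(\alpha)e^{i\int f\,d\beta}\bigr]=\E\Bigl[\Phi(\alpha)\prod_k\cos\Bigl(\int_{I_k}f\,d\beta\Bigr)\Bigr].
\]
Now let the mesh tend to zero. For any $\eps>0$, the finitely many atoms of $\alpha$ in the support of $f$ with mass at least $\eps$ eventually lie in separate intervals. The remaining intervals contribute $O(\eps)$ to $\sum_k(\int_{I_k}f\,d\beta)^2$. Therefore
\begin{equation}\label{signs}
\E\bigl[\Phi(\alpha)e^{i\int f\,d\beta}\bigr]=\E\Bigl[\Phi(\alpha)\prod_\mu\cos\bigl(f(\mu)\beta(\{\mu\})\bigr)\Bigr],
\end{equation}
where the product runs over the atoms of $\alpha$.

If $\alpha_+$ and $\alpha_-$ have a common atom, then $L$ has an eigenfunction that vanishes at the origin. For a given $q$, only countably many points are zeros of eigenfunctions. By stationarity and Fubini's theorem, common atoms therefore occur with probability zero. So $|\beta(\{\mu\})|=\alpha(\{\mu\})$ for all $\mu$, and \eqref{signs} is the characteristic function of the conditional law described in (c).
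\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:limit}]
The $\nu_n$ lie in one of the compact sets $\cE_\Lambda$. By Lemma~\ref{L:gamma}, each limit point has density of states $N$. Any two states in $\cE$ with this density of states have the same $\gamma$. By Proposition~\ref{P:abc} and Corollary~\ref{C:law}, they give the same law to $\alpha$. By (c), they give the same law to $(\alpha_+,\alpha_-)$, and so they coincide by (W4). We call this state $\nu_N$.
\end{proof}

\section{Thermalization}\label{S:therm}

\begin{lemma}\label{L:approx}
Let $q_0$ be homogeneous, with Lyapunov exponent $\gamma$. Let $q^\ell\in L^2(\R/\ell\Z)$ satisfy $\ell^{-1}\int_0^\ell|q^\ell-q_0|^2\to0$, and let $\nu^\ell$ be Haar measure on the isospectral torus of $q^\ell$. Then $\nu^\ell\to\nu_N$, where $N$ is the density of states of $q_0$, and $\nu_N$ has Lyapunov exponent $\gamma$.
\end{lemma}

\begin{proof}
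Let $x$ be uniformly distributed on $[0,\ell]$. Then $\tau_xq^\ell-\tau_xq_0\to0$ in probability in $L^2_\loc$. Hence the laws $P^\ell$ of $\tau_xq^\ell$ converge to the state associated to $q_0$. These laws are states with bounded $\jb{q^2}$, so their Lyapunov exponents converge to $\gamma$. By (T3), $P^\ell$ and $\nu^\ell$ have the same $\jb{q^2}$ and the same Lyapunov exponent. By \eqref{gamma bound}, the densities of states converge to $\frac1{2\pi}\Delta\gamma=N$, and Theorem~\ref{T:limit} applies.
\end{proof}

\begin{lemma}\label{L:gauss}
Let $k$ be a non-zero, finitely supported sequence of integers. Under any Gaussian measure of full support on $H^1(\R/\ell\Z)$, the law of $k\cdot\omega$ is absolutely continuous. In particular, almost all data are non-resonant.
\end{lemma}

\begin{proof}
Expand the Gaussian in independent coordinates along vectors $e_1,e_2,\dots$ with dense span. We first note that the zero set of a real-analytic function $f\not\equiv0$ is null. Indeed, by Fubini's theorem it is contained, up to a null set, in the set of $q$ for which $f$ vanishes on $q+\operatorname{span}(e_1,\dots,e_n)$. The intersection of these sets over $n$ is empty.

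By (T4), $k\cdot\omega$ is real-analytic and non-constant. So its derivative in some direction $e_j$ is almost surely non-zero. On almost every line parallel to $e_j$, it is then a non-constant analytic function of one Gaussian variable, and such a function has an absolutely continuous law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:therm}]
Fix $\ell$ and write $q=q^\ell(0)$. For $\theta$ in the compact group $(\R/2\pi\Z)^{\mathbb N}$, let $F_q(\theta)$ be the value of $F$ at the potential with coordinates $(\bar q,(e^{i\theta_n}\zeta_n)_n)$. This is a continuous function of $\theta$ with mean $\int F\,d\nu^\ell$. By (T4), $F(q^\ell(t))=F_q(t\omega)$.

In case (i), Weyl's equidistribution theorem shows that the time average converges to $\int F\,d\nu^\ell$. Lemma~\ref{L:approx} then completes the proof.

In case (ii), let $\Gamma_n$ be the operator that integrates out $\theta_j$ for $j>n$ and takes the $n$th Fej\'er mean in the first $n$ angles. For each $q$ we have $\Gamma_nF_q\to F_q$ uniformly, so $\E\|\Gamma_nF_q-F_q\|_\infty\to0$. Moreover, $\E[\Gamma_nF_q(t\omega)]$ equals $\E\int F\,d\nu^\ell$ plus finitely many terms
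\[
\E\bigl[c_k(q)\,e^{it\,k\cdot\omega}\bigr],\qquad k\neq0,
\]
with $c_k$ bounded. These tend to zero as $t\to\infty$, by Lemma~\ref{L:gauss} and the Riemann--Lebesgue lemma. Thus $\E F(q^\ell(t))\to\E\int F\,d\nu^\ell$. Applying Lemma~\ref{L:approx} along subsequences on which \eqref{approx} holds almost surely, we see that this converges to $\int F\,d\nu_N$ as $\ell\to\infty$.
\end{proof}

\section{Bounded equilibria}\label{S:equil}

\begin{proof}[Proof of Theorem~\ref{T:unique}]
Let $\nu$ be an ergodic equilibrium carried by $\{\|q\|_{L^\infty}\leq r\}$.

\smallskip\noindent\textbf{Step 1: The law of $g$.}
By Birkhoff's theorem and Proposition~\ref{P:equil}, almost every sample of $\nu$ is homogeneous and has the same Lyapunov exponent as $\nu$. Applying Lemma~\ref{L:approx} to its periodizations, we see that $\nu_N$ is defined and has this Lyapunov exponent. By Propositions~\ref{P:equil} and~\ref{P:abc} and Corollary~\ref{C:law}, the function $\la\mapsto g_\la(0)$ has the same law under $\nu$ and $\nu_N$.

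Under any state, the origin is almost surely a Lebesgue point of $q$. By (W3), $q(0)$ is then a measurable function of $g_\cdot(0)$. Thus $\nu_N$ is also carried by $\{\|q\|_{L^\infty}\leq r\}$. On this ball, $g_\la^{\pm1}$ and $p_\la$ are holomorphic in $\la\in\Omega:=\C\setminus[-r,\infty)$, with local bounds that are uniform in $q$.

\smallskip\noindent\textbf{Step 2: Invariance.}
Both states satisfy
\begin{equation}\label{loop}
\E[X_bF]=0
\end{equation}
for all $b\in\Omega$ and every polynomial $F$ in finitely many $g_\la^{\pm1}$ and $p_\la$ with $\la\in\Omega$. Here $X_b$ acts by \eqref{Xg}. By analytic continuation, it suffices to verify this for non-real parameters. For $\nu$, it follows by differentiating along the flows.

For $\nu_N$, let $F=f(m_\pm(\la_1),\dots,m_\pm(\la_n))$, where $f\in C^1_c(\C_+^{2n})$ and $b$ or $\bar b$ is among the $\la_j$. By \eqref{XM} and the bound $|\partial_\la m_\pm|\leq\Im m_\pm/\Im\la$, the function $X_bF$ is bounded on $\cQ$ and continuous on its balls. So \eqref{loop} passes from finite-gap Haar measures to $\nu_N$. On $\{\|q\|_{L^\infty}\leq r\}$ the Weyl functions stay in a compact subset of $\C_+$, so every polynomial agrees with such an $F$ on a neighbourhood of their range.

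\smallskip\noindent\textbf{Step 3: The remaining moments.}
Write $\delta[F]=\int F\,d\nu-\int F\,d\nu_N$. We show by induction on $k$ that
\begin{equation}\label{induct}
\delta[\Phi\,p_{a_1}\cdots p_{a_k}]=0
\end{equation}
for all real $a_i<-r-1$ and all bounded measurable functions $\Phi$ of $g_\cdot(0)$. The variables $g_a$ and $p_a$ with $a<-r-1$ are bounded and determine $q$, so this proves the theorem. The case $k=0$ is Step 1.

Let $k\geq1$ and assume \eqref{induct} for fewer than $k$ factors. By the Stone--Weierstrass theorem, we may take $\Phi=\prod_{a\in B}g_a^{s_a}$, where $B\subset(-\infty,-r-1)$ is a finite set containing all the $a_i$ and the $s_a\geq0$ are integers. For a tuple $\mathbf a=(a_1,a_2,\dots)$ of points of $B$, let $p_{\mathbf a}=\prod_ip_{a_i}$, and define
\[
P_{\mathbf a}(b)=\delta[\Phi\,p_{\mathbf a}\,p_b]\quad(|\mathbf a|=k-1),\qquad
Q_{\mathbf a}(b)=\delta[\Phi\,p_{\mathbf a}\,p_b^2]\quad(|\mathbf a|=k-2).
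\]
These finitely many functions are holomorphic on $\Omega$. When $k=1$, there are no $Q_{\mathbf a}$.

For the moment, let $b<-r-1$ and $b\notin B$. We have $g'=pg$ and $p'=-\frac12p^2+2(q-\la)-2\rho^2$. By stationarity, $\delta[(\Phi p_{\mathbf a}p_b)']=0$. The terms of degree $k-2$ in $p$ vanish by the inductive hypothesis, which leaves
\begin{equation}\label{Q}
Q_{\mathbf a}=2\sum_{a\in B}s_aP_{(\mathbf a,a)}-\sum_iP_{(\mathbf a,a_i)} .
\end{equation}
Next, \eqref{Xg} gives
\[
X_b\rho_b=\tfrac14\partial_bp_b,\qquad\rho_bX_b\log g_a=\frac{p_a-p_b}{4(b-a)},\qquad\rho_bX_bp_a=-\frac{(p_a-p_b)^2}{8(b-a)}+\cdots,
\]
where the omitted terms are functions of $g$ alone. Applying \eqref{loop} to $F=\rho_b\Phi p_{\mathbf a}$ with $|\mathbf a|=k-1$, and using the inductive hypothesis again, we obtain
\[
\frac{d}{db}P_{\mathbf a}=\sum_{a\in B}s_a\,\frac{\delta[\Phi\,p_{\mathbf a}(p_b-p_a)]}{b-a}
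+\sum_i\frac{\delta[\Phi\,p_{\mathbf a\setminus i}(p_b-p_{a_i})^2]}{2(b-a_i)} .
\]
Here $\mathbf a\setminus i$ denotes $\mathbf a$ with its $i$th entry removed. We expand the right-hand side and eliminate the $Q$'s by \eqref{Q}. The vector $P=(P_{\mathbf a})$ then satisfies
\begin{equation}\label{fuchs}
\frac{dP}{db}=\sum_{a\in B}\frac{A_aP+v_a}{b-a},
\end{equation}
with constant matrices $A_a$ and constant vectors $v_a$. By analyticity, this holds throughout $\Omega\setminus B$.

The system \eqref{fuchs} has no singular points in the half-plane $\Re b>-r-1$, whose intersection with $\Omega$ is connected. Thus $P$ extends holomorphically across $[-r,\infty)$ and is entire. By Gronwall's inequality along rays, \eqref{fuchs} also shows that $P$ grows at most polynomially, so $P$ is a polynomial.

For real $b<-r$, both $-m_\pm(b)$ lie between $\sqrt{-b-r}$ and $\sqrt{-b+r}$. Hence $p_b\to0$ uniformly as $b\to-\infty$, and so $P\equiv0$. Taking $b\in B$ gives \eqref{induct}.
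\end{proof}

\section{The case against compact groups}\label{S:deift}

\begin{proof}[Proof of Corollary~\ref{C:deift}]
Let $\cT$ be the closure in $L^\infty$ of the orbit of $q_0$. Its elements are uniformly continuous and have precompact sets of translates, so they are almost periodic. The spatial mean of $\rho_\la$ is conserved by Lemma~\ref{L:ident} and is continuous on $L^\infty$. Thus all elements of $\cT$ have the same Lyapunov exponent $\gamma$, the same density of states $N$, and the same spectrum $\Sigma=\operatorname{supp}N$.

A commuting family of homeomorphisms of a compact metric space has an ergodic invariant probability measure. So $\cT$ carries an ergodic bounded equilibrium. By Theorem~\ref{T:unique} it is $\nu_N$, and so it has property (c).

Suppose that $Z=\{E\in\Sigma:\gamma(E)>0\}$ has positive Lebesgue measure. We first show, by Kotani's averaging argument (see \cite{CL}), that $\alpha_+$ has an atom in $Z$ with positive probability. By \cite{JM}, $\E\alpha_+=N((-\infty,E])\,dE$, so $\E\alpha_+(Z)>0$. By the theorems of Oseledets and Fubini, for almost every $q$ there is a Lebesgue null set $S(q)\subset Z$, unchanged by translating $q$, with the following property: at energies in $Z\setminus S(q)$, every solution either decays or grows exponentially at $+\infty$.

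The Herglotz function $\int_0^1m_+\,dx=\log(\psi_+(1)/\psi_+(0))$ has imaginary part locally bounded up to $\R$. Thus $\int_0^1\alpha_+(\tau_xq)\,dx$ is absolutely continuous. By stationarity, $\alpha_+(S(q))=0$ almost surely. On the other hand, $\alpha_+$ is carried by energies at which the Dirichlet solution is polynomially bounded. Consequently, $\alpha_+$ is purely atomic on $Z$, as required.

By (c), moving one atom from $\alpha_+$ to $\alpha_-$ preserves null sets. Hence there are $q,\tilde q\in\cT$ and an atom $\mu\in\Sigma$ of $\alpha_+(q)$ such that $\alpha_+(\tilde q)$ is $\alpha_+(q)$ with this atom deleted. Let $\phi$ be the corresponding Dirichlet eigenfunction on $(0,\infty)$. By (W4) and the Gelfand--Levitan formula for deleting an eigenvalue \cite{GT},
\[
\tilde q-q=2h'\quad\text{on }(0,\infty),\qtq{where}h(x)=\frac{\phi(x)^2}{\int_x^\infty\phi^2}=-\Bigl(\log\int_x^\infty\phi^2\Bigr)' .
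\]

The function $h$ is bounded because $q$ is. By the Bohl--Bohr theorem on bounded primitives, $h$ is therefore the restriction of an almost periodic function. It is non-negative and not identically zero, so there is a $T$ with $\int_x^{x+T}h\geq1$ for all $x\geq0$. This says that $\int_{x+T}^\infty\phi^2\leq e^{-1}\int_x^\infty\phi^2$. Using again that $q$ is bounded, we deduce that for some $\eps>0$,
\[
|\phi(y)|+|\phi'(y)|\lesssim e^{-\eps(y-x)}\bigl(|\phi(x)|+|\phi'(x)|\bigr)\quad\text{for all }0\leq x\leq y.
\]
Thus $L\psi=\mu\psi$ has an exponential dichotomy on $(0,\infty)$. As $q$ is almost periodic, it has one on $\R$, and so $\mu\notin\Sigma$ by \cite{Johnson}. This contradiction shows that $Z$ is a null set.
\end{proof}

\end{document}
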